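# Degraded Wiretap Channels with Random States Non-Causally Available at the Encoder: The Secrecy-Capacity Is Uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the physically degraded wiretap channel (WTC) whose i.i.d. state is known non-causally to the encoder. This model combines those of Wyner and of Gelfand and Pinsker, and its secrecy-capacity has been open since the work of Chen and Han Vinck. We prove that no algorithm approximates this capacity to a prescribed accuracy. The result holds even if the eavesdropper sees all but one bit of each symbol received by the legitimate user. It covers secret messages and secret keys, under weak secrecy and under semantic-security. For every $k$, we also construct a degraded channel on which the $k$-letter Goldfeld–Cuff–Permuter bound is strictly below capacity. The proof uses channels on which every good code must act as a family of permutations of the channel uses.

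## I. Introduction

Gelfand and Pinsker (GP) found the capacity of a state-dependent (SD) channel with non-causal channel state information (CSI) at the encoder [1]. Wyner found the secrecy-capacity of the degraded WTC [2], and Csiszár and Körner removed the degradedness assumption [3]. All three answers are single-letter formulas. The degraded SD-WTC with non-causal encoder CSI is the most direct combination of the first two problems. It reduces to the GP channel when the eavesdropper is absent, and to Wyner's channel when the state is constant.

The Gaussian version of this model was introduced by Mitrpant, Han Vinck and Luo [4]. Chen and Han Vinck [5] treated finite alphabets and obtained a lower bound by combining GP coding with wiretap coding. Later work addressed causal CSI [6], key generation [7] and general eavesdroppers. Prabhakaran, Eswaran and Ramchandran [8] added an inner codebook layer. Goldfeld, Cuff and Permuter [9] correlated that layer with the state and attained semantic-security (SS), and their scheme was extended to keys in [10]. On degraded channels the inner layer brings no gain, so the benchmark there is still the formula of [5]. It is natural to expect this formula to be the capacity, since each of its two terms has a single-letter converse when taken alone.

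In this paper we show that the formula is not the capacity, and that no formula which can be evaluated numerically takes its place. The secrecy-capacity of degraded SD-WTCs is an uncomputable function of the transition probabilities. This remains true when the legitimate output is $Y=(Z,Y')$, where $Z$ is the eavesdropper's output and $Y'$ is a single bit.

On the channels we construct, the secrecy rate measures how well the receiver can guess certain functions of the state and the input. We show that a code can guess well only by copying the state of each channel use into the input of another use, in a one-to-one manner. Further guessing tasks force the resulting permutations to compose correctly and reveal their fixed points. The capacity then encodes an optimization over finite permutation actions. Bowen, Chapman, Lubotzky and Vidick [11], [12], building on [13], proved that this optimum cannot be approximated.

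Uncomputability is known for channels with memory [14], and undecidability for network coding [15]. Our channels are memoryless and have one sender and one legitimate receiver. Marton's inner bound for broadcast channels was recently shown to be suboptimal [16]. Our guessing problem is related to non-causal coordination over a noisy channel [17], [18], but degradedness restricts which objectives a WTC can express. The proof also uses the Friedgut–Kalai–Naor theorem [19], an entropy form of the leftover hash lemma [20], and the telescoping argument of the GP converse.

Section II collects notation and two known results. Section III sets up the problem and states the main theorem, and Section IV derives its consequences. Section V contains the proofs, with the rigidity analysis deferred to the appendices. Section VI concludes.

## II. Notations and Preliminaries

Logarithms are to base 2, $[n]=\{1,\dots,n\}$, and $X_I=(X_j)_{j\in I}$. The field with $q$ elements is $\mathbb F_q$.

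Let $\Gamma$ be a finite set. The free group on $\Gamma$ has identity $e$. An *action* $\pi$ on $[m]$ assigns a permutation $\pi_s$ to each $s\in\Gamma$, and extends to words by $\pi_{vw}=\pi_w\circ\pi_v$.

**Definition 1 (Test).** A test $\mathcal T$ consists of $\Gamma$, a finite set $\mathcal W$ of words, and a function $u:2^{\mathcal W}\to[0,1]\cap\mathbb Q$. Set
$$\mathrm{Fix}_\pi(j)=\{w\in\mathcal W:\pi_w(j)=j\},\qquad \mathrm{val}(\pi)=\frac1m\sum_{j=1}^m u\big(\mathrm{Fix}_\pi(j)\big).$$
The value $\mathrm{val}(\mathcal T)$ is the supremum of $\mathrm{val}(\pi)$ over all $m$ and $\pi$.

A subgroup test of [11] is a test in this sense, with $u$ its acceptance probability and $\mathrm{val}(\mathcal T)$ its sofic value.

**Lemma 1 (Undecidability [11], [12]).** *No algorithm, given a test $\mathcal T$ and a rational $\epsilon>0$, outputs a rational number within $\epsilon$ of $\mathrm{val}(\mathcal T)$.*

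The word $e$ fixes every point, and $u$ may ignore some words. We may therefore assume that $\mathcal W$ is nonempty, that $e\notin\mathcal W$, and that $\mathcal W\cup\{e\}$ contains every suffix of its reduced words.

The second result is a biased form of the theorem of [19]. The standard proof is recalled in Appendix D.

**Lemma 2 (Dictators).** *Let $T_1,\dots,T_n$ be i.i.d. $\mathrm{Ber}(1/3)$. Let $\varphi:\{0,1\}^n\to\{0,1\}$ have Fourier weight $x$ above degree one with respect to this distribution. Then $\varphi$ differs from one of the functions $0,\,1,\,T_i,\,1-T_i$ with probability at most $c\sqrt x$, where $c$ is an absolute constant.*

## III. Degraded Wiretap Channels with Random States Non-Causally Available at the Encoder

### A. Problem Setup

An SD-WTC is specified by finite alphabets, a state distribution $p_S$ and a memoryless channel $p_{Y,Z|X,S}$. The encoder sees the whole i.i.d. sequence $S^n$ before choosing $X^n$, and may randomize. The receiver sees $Y^n$ and the eavesdropper sees $Z^n$. The channel is *degraded* if $p_{Y,Z|X,S}=p_{Y|X,S}\,p_{Z|Y}$.

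**Definition 2 (SS-Capacity).** $C_{\mathsf{Sem}}$ is the supremum of the rates of message codes for which the maximal error probability and $\max_{p_M}I(M;Z^n)$ both tend to zero.

**Definition 3 (Key Capacity).** In a key code of rate $R$, the encoder generates $X^n$ and a key $M\in[2^{nR}]$ from $S^n$ and private randomness. There is no public discussion. $C_{\mathsf{Key}}$ is the supremum of the rates for which $H(M)=nR-o(n)$, $I(M;Z^n)=o(n)$, and $M$ is decoded from $Y^n$ with vanishing error probability.

A uniform secret message is a key. Hence the weak-secrecy and strong-secrecy capacities, for messages and for keys, all lie between $C_{\mathsf{Sem}}$ and $C_{\mathsf{Key}}$.

### B. Main Result

**Theorem 1 (Degraded SD-WTCs Simulate Tests).** *There is an algorithm that, given a test $\mathcal T$ and a rational $\epsilon>0$, outputs rationals $\alpha,\beta>0$ and an SD-WTC with rational probabilities such that $Y=(Z,Y')$ with $Y'\in\{0,1\}$, and*
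$$\alpha\big(\beta+\mathrm{val}(\mathcal T)\big)\le C_{\mathsf{Sem}}\le C_{\mathsf{Key}}\le\alpha\big(\beta+\mathrm{val}(\mathcal T)+\epsilon\big).\tag{1}$$

These channels are degraded, since $Z$ is a function of $Y$. The proof is given in Section V.

**Remark 1 (Why Degradedness Does Not Help).** The GP converse uses the auxiliary variable $(M,Y^{i-1},S_{i+1}^n)$, while the secrecy converse uses $(M,Y^{i-1},Z_{i+1}^n)$. Future inputs may depend on the present state. The outputs $Z_{i+1}^n$ can then carry information about position $i$ that $S_{i+1}^n$ does not, and degradedness says nothing about this. Our codes exploit exactly this dependence.

## IV. Consequences

### A. Uncomputability

**Corollary 1.** *Let $C$ be any of the capacities of Section III-A. Channels are given by rational probabilities.*

1. *No algorithm approximates $C$ to a prescribed accuracy on all channels with $Y=(Z,Y')$ and $Y'$ binary.*
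2. *No algorithm approximates $C$ to within one bit on all degraded channels.*
3. *No algorithm outputs, for every degraded channel, a sequence of upper bounds converging to $C$.*

*Proof.* By (1), approximating $C$ within $\alpha\epsilon$ approximates $\mathrm{val}(\mathcal T)$ within $2\epsilon$. Lemma 1 gives the first claim. The $N$-fold product of a degraded channel is degraded and has capacity $NC$, which gives the second.

An algorithm as in the third claim, applied to (1) with $\epsilon=1,\frac12,\frac13,\dots$, would list upper bounds on $\mathrm{val}(\mathcal T)$ with infimum $\mathrm{val}(\mathcal T)$. Enumerating actions lists lower bounds with the same supremum. Running both procedures contradicts Lemma 1. ∎

In particular, the capacity is not given by finitely many maximizations and minimizations of mutual information expressions over simplices of computable dimension.

### B. Comparison to the Previous Benchmark

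Theorem 1 of [9] states that $C_{\mathsf{Sem}}$ is at least
$$R_{\mathsf A}=\max\min\big\{I(V;Y|U)-I(V;Z|U),\ I(U,V;Y)-I(U,V;S)\big\},$$
where the maximum is over $p_{U,V,X|S}$ with $I(U;Y)\ge I(U;S)$. On a degraded channel the first term is at most $I(U,V;Y|Z)$, so a constant $U$ is optimal and $R_{\mathsf A}$ is the bound of [5]. Applying it to blocks of $k$ letters gives
$$C_{\mathsf{Sem}}\ge R_k\triangleq\frac1k\max_{p_{V,X^k|S^k}}\min\big\{I(V;Y^k|Z^k),\ I(V;Y^k)-I(V;S^k)\big\}.\tag{2}$$

Each $R_k$ is computable, so Corollary 1 implies that none of them always equals the capacity. The next theorem identifies channels on which they fail, and its proof does not use Lemma 1. Let $\mathcal T_k$ be the test with $\Gamma=\{s\}$, $\mathcal W=\{s,s^2,\dots,s^k\}$ and $u(F)=\mathbb 1\{F=\emptyset\}$.

**Theorem 2 (No Fixed Blocklength Suffices).** *For every $k\ge1$, the channel constructed in Section V from $\mathcal T_k$, with a sufficiently large parameter $\lambda$, satisfies $R_k<R_{k+1}\le C_{\mathsf{Sem}}$.*

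For $k=1$, the code that beats $R_{\mathsf A}$ exchanges the states of two channel uses.

## V. Proofs of Theorems 1 and 2

Fix a test and a large integer $\lambda$, and set $q=2^{\lambda^4}$ and $\gamma=\lambda^{-4}$. All constants in $O(\cdot)$ are computable from the test. They do not depend on $\lambda$, the blocklength or the code.

**Links:** The state contains two symbols $A,B\in\mathbb F_q$. The input contains symbols $A^s\in\mathbb F_q$ for $s\in\Gamma$ and $B^w\in\mathbb F_q$ for $w\in\mathcal W$. Put $B^e=B$. A *link* $\ell$ is a pair of tuples $V^\ell,U^\ell\in\mathbb F_q^{r_\ell}$ formed from these symbols, as follows.

| Link | $V^\ell$ | $U^\ell$ | $r_\ell$ |
|---|---|---|---|
| generator link $s\in\Gamma$ | $A$ | $A^s$ | 1 |
| word link $w\in\mathcal W$ | $B$ | $B^w$ | 1 |
| relation link $(s,w)$, for $s\in\Gamma$ and $w,sw\in\mathcal W\cup\{e\}$ | $(A,B^w)$ | $(A^s,B^{sw})$ | 2 |

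Number the links $1,\dots,L$, with the relation links last. Let $d_\ell=(\ell+2)r_\ell$ and $\Delta=\sum_\ell d_\ell$.

**State and Input:** For each link, the state contains $P^\ell=(P^\ell(0),P^\ell(1))$ and the input contains $Q^\ell=(Q^\ell(0),Q^\ell(1))$. Each of these four *cells* lies in $\mathbb F_q^{d_\ell}$. The state $S=(A,B,P^1,\dots,P^L)$ is uniform. The input is
$$X=\big((A^s)_s,\,(B^w)_w,\,Q^1,\dots,Q^L,\,F,\,K\big),$$
where $F\subseteq\mathcal W$ and $K\in\{0,1\}$.

**Common Output:** For each link the channel draws, independently, a bit $T^\ell\sim\mathrm{Ber}(1/3)$ and a uniform matrix $G^\ell\in\mathbb F_q^{r_\ell\times2d_\ell}$. Both receivers get
$$O=\big(T^\ell,\ Q^\ell(T^\ell),\ G^\ell,\ G^\ell P^\ell+U^\ell\big)_{\ell\in[L]}.$$

**Questions:** A *question* asks for a target, given a hint. There is a trivial question, whose target is constant, and there are four questions for each link.

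| Success indicator | Target | Hint |
|---|---|---|
| $a^\ell_t$, for $t=0,1$ | $P^\ell(t)$ | none |
| $b^\ell$ | $P^\ell$ | $P^\ell(0)+P^\ell(1)$ |
| $c^\ell$ | $V^\ell$ | $Q^\ell$ |

The *score* of a set of guesses at one position is
$$\Xi=\lambda\sum_{\ell}\Big[\frac{d_\ell}2\big(a_0^\ell+a_1^\ell+b^\ell\big)+c^\ell\Big]+u(F)+\sum_{w\in\mathcal W}\Xi_w,\tag{3}$$
where, with superscript $w$ denoting the word link,
$$\Xi_w=9a_0^w+\tfrac94\,a^w_{T^w}\mathbb 1\{w\in F\}+\big(\tfrac94\,a^w_{1-T^w}+\tfrac54\big)\mathbb 1\{w\notin F\}.$$
Let $\omega_\theta(F,T)\ge0$ be the coefficient of the success indicator of question $\theta$ in (3). Terms without a success indicator are assigned to the trivial question. Set
$$\alpha=\frac{\gamma}{\max_{F,T}\sum_\theta\omega_\theta(F,T)},\qquad\beta=\lambda(\Delta+L)+\tfrac{33}4|\mathcal W|.$$

The terms $\Xi_w$ detect fixed points. Suppose that $F_j$ is given, and that at position $j$ the cell of $P^w_j$ with index $T^w_i$ is the only one guessed correctly. Two independent $\mathrm{Ber}(1/3)$ bits agree with probability $5/9$, so
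$$\mathbb E\,\Xi_w=\tfrac{33}4-\mathbb 1\big\{\text{exactly one of } w\in F_j \text{ and } i=j \text{ holds}\big\}.\tag{4}$$
If the index is $1-T^w_i$ instead, then $\mathbb E\,\Xi_w\le3+\frac72$, which is below both values in (4).

**The Wiretap Channel:** After generating $O$, the channel selects question $\theta$ with probability $\alpha\,\omega_\theta(F,T)$, and otherwise selects none. If $\theta$ is selected, the channel draws a uniformly random function $\chi$ from the target alphabet to $\{0,1\}$ and outputs
$$Z=(O,\theta,\text{hint},\chi),\qquad Y'=\chi(\text{target})\oplus K.$$
Otherwise $Z=O$ and $Y'=0$. In both cases $Y=(Z,Y')$.

A question is selected with probability at most $\gamma$. We may therefore realize the channel by first drawing a set $\Phi\subseteq[n]$, containing each position independently with probability $\gamma$, and selecting questions only inside $\Phi$. Then $Y^n$ is a function of $O^n$, $(S,X)_\Phi$, $\Phi$ and further independent randomness.

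**Direct Part:** Let $\pi$ be an action on $[m]$. Put $\rho_\ell=\pi_s$ for the links $s$ and $(s,w)$, and $\rho_\ell=\pi_w$ for the word link $w$. On a block of $m$ letters, let
$$A^s_j=A_{\pi_s(j)},\qquad B^w_j=B_{\pi_w(j)},\qquad Q^\ell_{\rho_\ell(j)}=P^\ell_j,\qquad F_j=\mathrm{Fix}_\pi(j).$$
Let $K^m$ be uniform and independent of the state. For every link, $U^\ell_j=V^\ell_{\rho_\ell(j)}$.

Write $i=\rho_\ell(j)$. The output $O_i$ contains the cell $P^\ell_j(T^\ell_i)$. This answers one cell question at position $j$, and also question $b^\ell$ once its hint is given. The hint $Q^\ell_i=P^\ell_j$, together with $O_j$, determines $U^\ell_j=V^\ell_i$. This answers question $c^\ell$ at position $i$. Counting only these questions and the trivial one, (4) shows that the mean score is $\beta+\mathrm{val}(\pi)$.

Whenever one of these questions is selected at $j$, which is visible from $Z^m$, the receiver learns $K_j$. Both $S^m$ and $Z^m$ are independent of $K^m$. Taking $V=K^m$ in (2) gives
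$$C_{\mathsf{Sem}}\ge R_m\ge\frac1m\sum_jI(K_j;Y^m)\ge\alpha\big(\beta+\mathrm{val}(\pi)\big).\tag{5}$$
This is the lower bound in (1).

**From Secrecy to Guessing:** The converse starts by turning any secrecy rate into a score.

**Lemma 3.** *Let $M$ be jointly distributed with $(S^n,X^n)$, and let the channel generate the outputs. There are guesses, those at position $i$ being functions of $\Psi_i=(M,O^n,(Y_j)_{j\ne i})$ and the hint, such that*
$$I(M;Y^n|Z^n)\le\alpha\sum_i\mathbb E\,\Xi_i.$$

*Proof.* Since $Y_i'=0$ when no question is selected,
$$I(M;Y^n|Z^n)\le\sum_i\big[\mathbb P(\text{a question is selected at }i)-H(Y'_i|\Psi_i,Z_i)\big].$$
Condition on $\Psi_i$, the selected question and its hint. Let $f$ be the target, and set $m_v=\mathbb E[(-1)^{K_i}\mathbb 1\{f=v\}]$. The function $\chi_i$ is still uniform and independent of $(f,K_i)$. A bit with bias $x$ has entropy at least $1-x^2$. The conditional entropy of $Y_i'$ given $\chi_i$ therefore falls short of 1 by at most
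$$\mathbb E_\chi\Big(\sum_v(-1)^{\chi(v)}m_v\Big)^2=\sum_vm_v^2\le\max_v\mathbb P(f=v).$$
Use a maximizing $v$ as the guess. The $i$th term of the sum is then at most the probability that a question is selected and answered correctly. Given $(S_i,X_i,T_i)$, the selection is independent of $\Psi_i$, so this probability is $\alpha\,\mathbb E\,\Xi_i$. ∎

**Definition 4 (Strategy).** A strategy of length $n$ consists of:

- a random variable $\Upsilon$, independent of the states and of all $T_j^\ell,G_j^\ell$;
- inputs $X^n$ and side information $J$, both functions of $(S^n,\Upsilon)$;
- for each position and question, a guess that is a function of $(O^n,J,\Upsilon)$ and that question's hint at that position.

Its score is $\frac1n\sum_i\mathbb E\,\Xi_i$. It is *admissible* if
$$H(J|O^n,\Upsilon)\le2n\big(1+\gamma\log|\mathcal S\times\mathcal X|\big).$$
It is *$k$-local* if $[n]$ is split into blocks of $k$ positions and each guess uses $O^n$ only within its own block.

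**Proposition 1 (Rigidity).** *Every admissible strategy has score at most $\beta+\mathrm{val}(\mathcal T)+O(\lambda^{-1/2})$. If $\mathcal T=\mathcal T_k$, every admissible $k$-local strategy has score at most $\beta+O(\lambda^{-1/2})$.*

The proof occupies Appendices A and B.

**Converse for Theorem 1:** For a sequence of key codes of rate $R$, Fano's inequality and secrecy give $nR\le I(M;Y^n|Z^n)+o(n)$. In particular $R\le1$.

Let $\Upsilon$ consist of the encoder's randomness, $\Phi$, and the randomness used to select questions and functions $\chi$. Let $J=(M,(S,X)_\Phi)$. The guesses of Lemma 3 then form an admissible strategy, so
$$R\le\alpha\big(\beta+\mathrm{val}(\mathcal T)+O(\lambda^{-1/2})\big).$$
The constant is computable, so we can compute a $\lambda$ for which the error is at most $\epsilon$. This proves Theorem 1. ∎

**Proof of Theorem 2:** A cycle of length $k+1$ has value 1 for $\mathcal T_k$. By (5), $R_{k+1}\ge\alpha(\beta+1)$.

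Now take any $p_{V,X^k|S^k}$ that gives a positive rate in (2). Then
$$I(V;S^k)\le I(V;Y^k)\le I(V;O^k)+k\gamma\log|\mathcal S\times\mathcal X|.$$
By Lemma 3 with $M=V$, the rate is at most $\alpha$ times the mean score of certain guesses on one block.

We convert these guesses into a strategy on $N$ blocks by hybrid coding [21]. Use a random codebook of rate $I(V;S^k)+o(1)$ per block, choose a codeword $V^N$ with the likelihood encoder as in [9], and generate the inputs blockwise from $p_{X^k|V,S^k}$. The joint type of codeword and states converges to $p_{V,S^k}$. Typicality list decoding and Fano's inequality show that a suitable codebook satisfies
$$H(V^N|O^{kN})\le N\big[I(V;S^k)-I(V;O^k)\big]^++o(N).$$
With $J=(V^N,(S,X)_\Phi)$ and $\Upsilon$ as above, applying the guesses blockwise is an admissible $k$-local strategy for large $N$. Its score converges to the one-block score. Proposition 1 gives $R_k\le\alpha(\beta+O(\lambda^{-1/2}))$, which is less than $\alpha(\beta+1)$ for large $\lambda$. ∎

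## VI. Summary and Concluding Remarks

The secrecy-capacity of the degraded SD-WTC with non-causal encoder CSI is uncomputable, although the two problems it combines have single-letter solutions. The bound of [5], [9] is not tight on this class, and neither is its extension to any fixed number of letters. No algorithmic hierarchy of converse bounds converges to the capacity. The same uncomputability holds for secret-key generation.

The theorem concerns algorithms that receive the channel as input, and our channels have large alphabets. We do not exhibit a single channel whose capacity is an uncomputable number. Nor do we exclude descriptions that quantify over unbounded auxiliary variables, such as those in [22]. We leave open whether $R_{\mathsf A}$ is within a constant factor of the capacity on all degraded channels.

## Appendix A: Masking Lemmas

### A. Conventions

An admissible strategy has $H(J|O^n,\Upsilon)=O(\lambda^{-4})\,n\log q$. By Markov's inequality, outside a set of values of $\Upsilon$ of probability $O(\lambda^{-2})$, the conditional entropy of $J$ given $O^n$ is at most $\lambda^{-2}n\log q$. Scores are $O(\lambda)$, so it suffices to prove Proposition 1 for one such value of $\Upsilon$. Thus $X^n$ and $J$ are now functions of $\Omega\triangleq S^n$.

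A *slot* is a pair $(\ell,j)\in[L]\times[n]$. Omitting an index denotes the array over that index. In particular, $G$ is the array of all matrices. Put $g^\ell_j=G^\ell_jP^\ell_j+U^\ell_j$.

A *run* is an array $T$ of i.i.d. $\mathrm{Ber}(1/3)$ bits, independent of $(\Omega,G)$. Different runs may depend on one another, and all share $\Omega$ and $G$. Each run has its own observations $y^\ell_j=Q^\ell_j(T^\ell_j)$ and its own guesses.

To *rotate* a run on a set of slots chosen independently of it, write each bit as $\mathbb 1\{\zeta=0\}$ with $\zeta$ uniform on $\mathbb Z_3$. Then add $0$, $1$ or $2$ to $\zeta$ on that set. This produces three runs, in which each bit of the set takes both values.

A *label* is any random variable with entropy $O(n)$ bits. Runs, success indicators and random sets of slots are labels. We use $O(1)$ labels and denote them collectively by $\Theta$. Define
$$\mathsf H(\,\cdot\,)=\frac{H(\,\cdot\,|G,\Theta)}{n\log q},$$
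and define $\mathsf I$ in the same way. Adding a label changes these quantities by $O(\lambda^{-4})$, so we add labels as needed. For a collection $W$ of field symbols selected by labels, $\dim W$ is the expected number of its symbols divided by $n$.

The signs $\approx$ and $\lesssim$ hide errors of size $O(\lambda^{-1})$ until Lemma 2 is applied, and $O(\lambda^{-1/2})$ afterwards. Every other step is linear in the errors. Write $W\preceq N$ if $\mathsf H(W|N)\approx0$, and $W\equiv N$ if this holds in both directions. We use two facts.

**(F1)** If $\mathsf H(W)\ge\dim W-x$, the same holds for every subcollection of $W$ selected by labels. For $W=\Omega$ it holds with $x=O(\lambda^{-4})$. Hence disjoint subcollections of $\Omega$ are nearly independent.

**(F2)** If $W_1,W_2$ are subcollections of $\Omega$ and $N\preceq W_1$, $N\preceq W_2$, then $N\preceq W_1\cap W_2$. Indeed,
$$\mathsf H(N|W_1\cap W_2)\le\mathsf H(N|W_1)+\mathsf H(N|W_2)+\mathsf I(W_1;W_2|W_1\cap W_2).$$

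### B. Two Lemmas

Let the labels select a set $\mathcal C$ of slots and, in each of them, one *hidden* cell of $P^\ell_j$. Let $\bar P_{\mathcal C}$ be the collection of hidden cells, and let $\mathcal C_\ell$ be the part of $\mathcal C$ in link $\ell$. The first lemma says that $g_{\mathcal C}$ looks uniform unless the hidden cells are partly known.

**Lemma 4 (Masking).** *Let $E$ be a function of $(\Omega,\Theta)$ that contains the non-hidden cell of each slot of $\mathcal C$. Set*
$$\delta_\ell=\dim g_{\mathcal C_\ell}-\mathsf H\big(g_{\mathcal C_\ell}\,\big|\,g_{\mathcal C_1},\dots,g_{\mathcal C_{\ell-1}},E\big)\ge0.$$
*Then*
$$\sum_\ell(\ell+2)\,\delta_\ell\le\dim\bar P_{\mathcal C}-\mathsf H(\bar P_{\mathcal C}|E)+O(\lambda^{-4}).\tag{6}$$
*In particular, $\dim g_{\mathcal C}-\mathsf H(g_{\mathcal C}|E)$ is at most one third of the right-hand side.*

The proof is in Appendix C.

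**Lemma 5 (Decoding Without Slack).** *Let $E,W,N$ be functions of $(\Omega,\Theta)$. Suppose that $(E,W)$ contains the non-hidden cells of $\mathcal C$, and that*
$$\mathsf H(\bar P_{\mathcal C}|E,W)\approx\dim\bar P_{\mathcal C},\qquad W\preceq(E,N,g_{\mathcal C}),\qquad\mathsf H(N|E)\lesssim\mathsf H(W|E).$$
*Then $(E,N)\equiv(E,W)$.*

*Proof.* By Lemma 4 and the hypotheses,
$$\mathsf H(W,g_{\mathcal C}|E)\approx\mathsf H(W|E)+\dim g_{\mathcal C}\gtrsim\mathsf H(N|E)+\dim g_{\mathcal C}\ge\mathsf H(N,g_{\mathcal C}|E)\approx\mathsf H(N,W,g_{\mathcal C}|E).$$
The last term is at least the first, so all the terms are approximately equal. Hence $\mathsf H(N|E)\approx\mathsf H(W|E)$ and $N\preceq(E,W,g_{\mathcal C})$.

Let $x=\mathsf H(N|E,W)$. Conditioning on $N$ lowers the entropy of $\bar P_{\mathcal C}$ by at most $x$. Lemma 4 applied to $(E,W,N)$ gives
$$x\approx\mathsf I(N;g_{\mathcal C}|E,W)\le\dim g_{\mathcal C}-\mathsf H(g_{\mathcal C}|E,W,N)\lesssim x/3.$$
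So $x\approx0$. Finally, $\mathsf H(W|E,N)=\mathsf H(W|E)+x-\mathsf H(N|E)\approx0$. ∎

## Appendix B: Proof of Proposition 1

We may assume that the score is at least $\beta$.

**Step 1: One cell is guessed in almost every slot.** Divide the slots of link $\ell$ into four classes:

- exactly one cell question is answered correctly;
- both are answered correctly;
- neither is answered correctly, but $b^\ell=1$;
- all remaining slots.

Let their expected fractions be $p_1,p_2,p_*,p_0$, which depend on $\ell$.

Let $\mathcal C$ consist of the first and last classes, and in each of its slots hide a cell that was not guessed. Let $W$ consist of the guessed cell in the first class and both cells in the second and third classes. Apply Lemma 4 with $E$ equal to all non-hidden cells of $P$. It gives
$$\mathsf H(W,g_{\mathcal C})\ge\dim W+\dim g_{\mathcal C}-O(\lambda^{-4}).$$
On the other hand, $(W,g_{\mathcal C})$ is determined by $y$, $g$, $J$ and the hints $P^\ell_j(0)+P^\ell_j(1)$ of the third class. We have $\dim y=\Delta$ and $\mathsf H(J|y,g)\le\lambda^{-2}$. Therefore
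$$\sum_\ell\big[d_\ell p_1+(2d_\ell-r_\ell)p_2+(d_\ell-r_\ell)p_*\big]\le\Delta+O(\lambda^{-2}).\tag{7}$$

The mean of $\sum_\ell\frac{d_\ell}2(a^\ell_0+a^\ell_1+b^\ell)$ is at most $\Lambda\triangleq\sum_\ell d_\ell(p_1+\frac32p_2+\frac12p_*)$. Using (7) with $r_\ell\le d_\ell/3$, and then using $p_1+p_2+p_*+p_0=1$, we get
$$\Lambda\le\Delta-\tfrac16\sum_\ell d_\ell(p_2+p_*)+O(\lambda^{-2}),\qquad\Lambda=\Delta+\sum_\ell d_\ell\big(\tfrac12p_2-\tfrac12p_*-p_0\big).$$
Averaging these with weights $\frac67$ and $\frac17$ yields $\Lambda\le\Delta-\frac1{14}\sum_\ell d_\ell(1-p_1)+O(\lambda^{-2})$.

Call a slot *good* if it is in the first class and $c^\ell=1$. Let $\eta n$ be the expected number of other slots. The first term of (3) then has mean at most
$$\lambda(\Delta+L)-\lambda\eta/14+O(\lambda^{-1}).\tag{8}$$
The other terms are $O(1)$ and the score is at least $\beta$. Hence $\eta=O(\lambda^{-1})$.

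For each run, let $\hat T^\ell_j$ be the index of the guessed cell in a good slot, and $0$ otherwise. It is a function of $(\Omega,G,T)$. Put $D^\ell_j=P^\ell_j(\hat T^\ell_j)$. From now on, the hidden cell is the other one. The slots that are not good carry entropy $O(\eta)$. So for every label set $I\subseteq[n]$,
$$D\preceq(y,g),\qquad V^\ell_I\preceq(Q^\ell_I,y,g).\tag{9}$$

**Step 2: Two applications of Lemma 5.** First take all slots, a constant $E$, $W=D$ and $N=y$. Since $\mathsf H(y)\le\Delta\approx\mathsf H(D)$, every run satisfies
$$y\equiv D.\tag{10}$$
Rotating all slots exposes every cell of $Q$. Hence $Q\preceq P$.

Call $V^\ell$ *fresh* if $\mathsf H(V^\ell|P)\approx r_\ell$. A fresh $V^\ell$ is nearly uniform and nearly independent of $(P,Q)$. Suppose $V^\ell$ is fresh, and let $I,I'$ be label sets of equal size. We claim that
$$Q^\ell_{I'}\preceq(D,P^\ell_I)\quad\Longrightarrow\quad(P,U^\ell_I)\equiv(P,V^\ell_{I'}).\tag{11}$$

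To see this, use Lemma 5 with $E=(D,P^\ell_I)$, $W=V^\ell_{I'}$ and $N=U^\ell_I$. Let $\mathcal C$ be all slots outside $\{\ell\}\times I$. Its first and third hypotheses follow from freshness and (F1). The second follows from (9) and (10), because $E$ and $N$ determine $g^\ell_I$.

**Step 3: Separating the links.** Write $P^{\setminus\ell}$ for $P$ without link $\ell$. We show by induction on $\ell$ that $V^\ell$ is fresh, and that
$$(P,U^\ell)\equiv(P,V^\ell),\qquad Q^k\preceq P^{\setminus\ell}\quad\text{for all }k\ne\ell.\tag{12}$$

If $V^\ell$ consists of state symbols, it is fresh. Otherwise $V^\ell=(A,B^w)$, and the earlier word link gives $(P,B^w)\equiv(P,B)$. So $V^\ell$ is fresh in this case too. The earlier stages and (F2) also give $Q^\ell\preceq P^{\ge\ell}$.

Apply Lemma 4 with $E=(D,Q^\ell,V^\ell)$ to all slots of links $1,\dots,k$. The numbers $\delta_i$ do not depend on $k$. By (F1) and freshness,
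$$\sum_{i\le k}(i+2)\,\delta_i\lesssim\mathsf I(Q^\ell;\bar P^{\le k}|D).\tag{13}$$
For $k=\ell-1$ the right-hand side is approximately zero, so $\delta_i\approx0$ for $i<\ell$. For $k=L$ it is at most $\mathsf H(Q^\ell|D)$. This is $\lesssim d_\ell=(\ell+2)r_\ell$, because half of $Q^\ell$ is $y^\ell$ and $y^\ell\preceq D$. In the other direction, (9) and (10) give
$$\sum_i\delta_i=\dim g-\mathsf H(g|E)\ge\mathsf I(V^\ell;g|D,Q^\ell)\approx\mathsf H(V^\ell|D,Q^\ell)\approx r_\ell.$$
The weights $i+2$ are strictly increasing, so these bounds force $\delta_\ell\approx r_\ell$.

Now (13) with $k=\ell$, together with $Q^\ell\preceq P^{\ge\ell}$, gives $\mathsf I(Q^\ell;P^\ell|D)\gtrsim d_\ell$. Both $\mathsf H(Q^\ell|D)$ and $\mathsf H(P^\ell|D)$ are $\lesssim d_\ell$. Therefore
$$(D,Q^\ell)\equiv(D,P^\ell).\tag{14}$$
The first part of (12) follows from (11) with $I=I'=[n]$.

For the second part, rotate a run on all slots of link $\ell$. Index the three runs by $(0),(1),(2)$. By (14) and (10),
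$$P^\ell\preceq(D_{(0)},Q^\ell)\preceq(y_{(0)},y_{(1)},y_{(2)})\preceq(D_{(0)},D_{(1)},D_{(2)}).\tag{15}$$
By (F1), almost every cell of $P^\ell$ occurs in one of the three runs. Each run takes one cell per slot, so almost no cell of $P^\ell$ occurs in all three.

For $k\ne\ell$, the array $y^k$ is the same in the three runs, and $y^k\preceq D_{(a)}$ for each $a$. Hence $y^k\preceq P^{\setminus\ell}$ by (F2). This holds for every initial run, so rotating link $k$ gives $Q^k\preceq P^{\setminus\ell}$. The induction is complete.

It follows from (12) and (F2) that $Q^\ell\preceq P^\ell$. With (10) and (F2), this gives $y^\ell\preceq D^\ell$. Since $\mathsf H(y)\approx\Delta$, each $y^\ell$ has entropy approximately $d_\ell$. Hence
$$y^\ell\equiv D^\ell\quad\text{in every run}.\tag{16}$$
The three arrays $D^\ell_{(a)}$ in (15) cover almost all of $P^\ell$, and each is determined by $Q^\ell$. Therefore $\mathsf H(Q^\ell)\approx2d_\ell$.

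**Step 4: Extracting permutations.** Fix $\ell$. Let $\mathrm{dist}$ denote the expected fraction of positions at which two arrays differ. For two runs $T,T'$, apply (F1) to $Q^\ell$ and to $P^\ell$:
$$\mathsf H(y^\ell,y'^\ell)\approx d_\ell\big(1+\mathrm{dist}(T^\ell,T'^\ell)\big),\qquad\mathsf H(D^\ell,D'^\ell)\approx d_\ell\big(1+\mathrm{dist}(\hat T^\ell,\hat T'^\ell)\big).$$
By (16),
$$\mathrm{dist}(\hat T^\ell,\hat T'^\ell)\approx\mathrm{dist}(T^\ell,T'^\ell).\tag{17}$$

First let the two runs agree on link $\ell$ and be independent elsewhere. Fixing a suitable value of $T'$ on the other links gives a function $\varphi(\Omega,G,T^\ell)$ with $\mathrm{dist}(\hat T^\ell,\varphi)\approx0$.

Given $(\Omega,G)$, consider the Fourier expansion of $\varphi_j$ in $T^\ell$. Let $x_k$ be its weight at degree $k$, averaged over $j$ and $(\Omega,G)$. Obtain $T'$ by keeping each bit with probability $\tau$ and resampling it otherwise. Then (17) reads
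$$2\sum_{k\ge1}(1-\tau^k)\,x_k\approx\tfrac49(1-\tau).$$
The cases $\tau=0$ and $\tau=\frac12$ give $\sum_{k\ge1}x_k\approx\frac29$ and $\sum_{k\ge2}x_k\approx0$.

By Lemma 2 and Jensen's inequality, the $\varphi_j$ are on average close to constants or to functions $T^\ell_i$ and $1-T^\ell_i$. The latter have variance $\frac29$, which is also the average variance of the $\varphi_j$. So the constants are a negligible fraction. We obtain a map $\rho_\ell:[n]\to[n]$ and bits $z^\ell_j$, all functions of $(\Omega,G)$, such that
$$\mathrm{dist}\Big(\hat T^\ell,\ \big(T^\ell_{\rho_\ell(j)}\oplus z^\ell_j\big)_{j}\Big)\approx0.\tag{18}$$

Resampling $T^\ell$ outside the image of $\rho_\ell$ leaves the second array in (18) unchanged. By (17), the complement of the image has negligible expected density. After changing $\rho_\ell$ at a negligible fraction of points, we may assume that it is a permutation.

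**Step 5: The permutations compose correctly.** Let $I\subseteq[n]$ be a function of $(\Omega,G)$ and independent randomness, and let $I'=\rho_\ell(I)$. Take an independent run and rotate link $\ell$ outside $I'$.

The array $y^\ell_{I'}$ is the same in the three runs. By (18), almost no cell of $P^\ell_j$ with $j\notin I$ occurs in all three arrays $D^\ell$. So (16) and (F2) give $y^\ell_{I'}\preceq P^\ell_I$. Rotating on $I'$ gives $Q^\ell_{I'}\preceq P^\ell_I$. By (11),
$$(P,U^\ell_I)\equiv(P,V^\ell_{\rho_\ell(I)}).\tag{19}$$

Let $\pi_s$ be the permutation of the generator link $s$. These permutations define an action $\pi$ on $[n]$, depending on $(\Omega,G)$. Let $\rho_w$ be the permutation of the word link $w$, and let $\rho_e$ be the identity.

Consider a relation link $(s,w)$ with permutation $\rho$. Apply (19) to it, and then to the links $s$, $sw$ and $w$. This gives
$$\big(P,\,A_{\pi_s(I)},\,B_{\rho_{sw}(I)}\big)\equiv\big(P,\,A_{\rho(I)},\,B_{\rho_w\rho(I)}\big).$$
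By (F1), both $\pi_s(I)\,\triangle\,\rho(I)$ and $\rho_{sw}(I)\,\triangle\,\rho_w\rho(I)$ have negligible expected density.

Take $I$ to be a uniformly random set. For two permutations, the expected size of the symmetric difference of their images of $I$ is half the number of points at which they disagree. Thus $\rho\approx\pi_s$ and $\rho_{sw}\approx\rho_w\circ\pi_s$, in the sense of agreement outside a negligible expected fraction of points.

Every word in $\mathcal W$ is $sw'$ or $s^{-1}w'$ for a shorter $w'\in\mathcal W\cup\{e\}$. Induction on length therefore gives
$$\rho_w\approx\pi_w\qquad\text{for all }w\in\mathcal W.\tag{20}$$

**Step 6: Bounding the score.** Given $(\Omega,G)$, the sets $F_j$ are fixed. By (18), (20), (4) and the sentence following (4), the mean of $u(F_j)+\sum_w\Xi_w$ is at most the mean of
$$\tfrac{33}4|\mathcal W|+u(F_j)-\big|F_j\,\triangle\,\mathrm{Fix}_\pi(j)\big|,$$
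up to $O(\lambda^{-1/2})$. Since $u$ takes values in $[0,1]$, this expression is at most $\frac{33}4|\mathcal W|+u(\mathrm{Fix}_\pi(j))$. Adding (8), the score is at most
$$\beta+\mathbb E\,\mathrm{val}(\pi)+O(\lambda^{-1/2}).$$
This proves the first claim.

For a $k$-local strategy, $\hat T^\ell_j$ depends on $T$ only within the block of $j$. If $\rho_\ell(j)$ lies outside that block, the two bits compared in (18) differ with probability at least $\frac13$. So $\pi_s$ maps almost every point into its own block.

For almost every $j$, the $k+1$ points $j,\pi_s(j),\dots,\pi_s^k(j)$ then lie in one block of size $k$. Two of them coincide, so one of $s,\dots,s^k$ fixes $j$. For $\mathcal T_k$ this gives $\mathbb E\,\mathrm{val}(\pi)=O(\lambda^{-1/2})$, which proves the second claim. ∎

## Appendix C: Proof of Lemma 4

Entropies in this appendix are in bits, with all conditioning shown.

We begin with a single slot. Let $P\in\mathbb F_q^{2d}$ take at most $q^d$ values, and let $U\in\mathbb F_q^r$ with $r\le d$. Let $G$ be an $r\times2d$ matrix, possibly dependent on $(P,U)$. Put $g=GP+U$ and $\kappa=2rd\log q-H(G|P,U)$. We claim that
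$$H(g|G)\ge\frac rdH(P)-2\kappa-3.\tag{21}$$

Let $\mu$ be the law of $P$. For a fixed matrix $G$, let $\nu_G$ be the law of $GP+U$ under the marginal law of $(P,U)$. By data processing,
$$H(g|G)\ge-\mathbb E\log\nu_G(g)-I(G;P,U)\ge-\mathbb E\log\nu_G(g)-\kappa.$$
If $G'$ is uniform, two pairs $(p,u)$ and $(p',u')$ with $p\ne p'$ collide with probability $q^{-r}$. So $\mathbb E\,\nu_{G'}(G'p+u)\le\mu(p)+q^{-r}$.

The relative entropy of the true law of $(P,U,G)$ from the law with an independent uniform matrix is $\kappa$. The variational formula for relative entropy thus gives
$$\mathbb E\log\frac{\nu_G(g)}{\mu(P)+q^{-r}}\le\kappa.$$
With $\imath=-\log\mu(P)$, we have
$$-\log\big(\mu(P)+q^{-r}\big)\ge\frac rd\min\{\imath,d\log q\}-1.$$
Moreover $\mathbb E[\imath-d\log q]^+\le\mathbb E[q^{-d}/\mu(P)]/\ln2<2$. Combining these inequalities proves (21).

Now order all slots $\sigma$ by link and then by position. Outside $\mathcal C$, replace $g_\sigma$ and $\bar P_\sigma$ by constants. Define
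$$\Pi_\sigma=(E,\Theta,G_{<\sigma},g_{<\sigma}),\qquad h_\sigma=H(g_\sigma|G_\sigma,\Pi_\sigma),\qquad h'_\sigma=H(g_\sigma|G_\sigma,\Pi_\sigma,\bar P_{>\sigma})\le h_\sigma.$$
Let $\kappa_\sigma=H(G_\sigma)-H(G_\sigma|G_{<\sigma},\Omega,\Theta)$. Since $G$ is independent of $\Omega$,
$$\sum_\sigma\kappa_\sigma=I(G;\Omega,\Theta)\le H(\Theta)=O(n).$$

The variables $\Pi_\sigma,\bar P_{>\sigma},P_\sigma,U_\sigma$ are functions of $(G_{<\sigma},\Omega,\Theta)$. For a slot of link $\ell$, applying (21) conditionally gives
$$H(\bar P_\sigma|\Pi_\sigma,\bar P_{>\sigma})\le(\ell+2)(h'_\sigma+2\kappa_\sigma+3).$$
Therefore
$$\begin{aligned}H(\bar P_{\ge\sigma}|\Pi_\sigma)-H(\bar P_{>\sigma}|\Pi_{\sigma+1})&=H(\bar P_\sigma|\Pi_\sigma,\bar P_{>\sigma})+I(\bar P_{>\sigma};G_\sigma,g_\sigma|\Pi_\sigma)\\&\le(\ell+2)(h'_\sigma+2\kappa_\sigma+3)+\kappa_\sigma+h_\sigma-h'_\sigma\\&\le(\ell+2)h_\sigma+O(\kappa_\sigma+1).\end{aligned}$$
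Summing over slots,
$$H(\bar P_{\mathcal C}|E,\Theta,G)\le\sum_\ell(\ell+2)\sum_{\sigma\text{ in link }\ell}h_\sigma+O(n).\tag{22}$$

Let $\Pi$ be $\Pi_\sigma$ for the first slot of link $\ell$. Expand $H(G^{\ge\ell},g^\ell|\Pi)$ by the chain rule, slot by slot. It is at least $H(G^{\ge\ell})-O(n)$ plus the sum of $h_\sigma$ over link $\ell$. It is also at most $H(G^{\ge\ell})+H(g^\ell|\Pi,G)$. Hence
$$\sum_{\sigma\text{ in link }\ell}h_\sigma\le H(g^\ell|g^{<\ell},E,\Theta,G)+O(n).$$
Insert this into (22) and divide by $n\log q$. Since $\dim\bar P_{\mathcal C_\ell}=(\ell+2)\dim g_{\mathcal C_\ell}$, we obtain (6). ∎

## Appendix D: Proof of Lemma 2

Write $\varphi=f+f'$, where $f=t_0+\sum_it_i\xi_i$ is the part of degree at most one and $\xi_i$ is the standardized version of $T_i$. Then $\|f'\|_2^2=x\le1$. Since $\varphi^2=\varphi$,
$$f^2-f=f'^2+f'(1-2\varphi),\qquad\text{so}\qquad\|f^2-f\|_1\le2\sqrt x.$$
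For polynomials of degree two in independent $\mathrm{Ber}(1/3)$ bits, the $L^2$ norm is at most an absolute constant times the $L^1$ norm [23, Ch. 10]. The degree-two part of $f^2-f$ is $2\sum_{i<j}t_it_j\xi_i\xi_j$, so $\sum_{i\ne j}t_i^2t_j^2=O(x)$.

Let $v=\sum_{i\ge1}t_i^2$ and $v_0=\max_{i\ge1}t_i^2$. Then
$$(v-v_0)^2\le v(v-v_0)\le\sum_{i\ne j}t_i^2t_j^2=O(x).$$
Thus $\varphi$ is within squared distance $O(\sqrt x)$ of a function of one coordinate. Rounding that function to $\{0,1\}$ increases the squared distance by a factor of at most four. ∎
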